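\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}

\title{Positive scalar curvature with bounded geometry and the uniformly finite fundamental class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Our setting is that of Block and Weinberger \cite{BW1}, \cite{BW2} and Whyte \cite{W}. A complete manifold has bounded geometry if its injectivity radius is bounded below and its curvature is bounded together with all covariant derivatives. Its bounded distortion class consists of the metrics which are bi-Lipschitz to the given one and have bounded derivatives of all orders with respect to it. The basic example is the universal cover of a closed manifold, whose class contains the periodic metrics and a great many others. We say that $M$ \emph{admits positive scalar curvature} if some metric in its class has scalar curvature $\kappa\geq c>0$. The problem is to decide which manifolds do.

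For closed simply connected manifolds of dimension $n\geq5$ the answer is due to Gromov and Lawson \cite{GL} and Stolz \cite{St1}. A non-spin manifold always does, and a spin manifold does exactly when its class in connective real $K$-theory $ko_n$ vanishes. For open manifolds, \cite{BW2} and \cite{W} settle the case of infinite connected sums on a manifold of positive scalar curvature, where the obstruction is a class in $H_0^{uf}$.

We prove the analogue of the Gromov--Lawson--Stolz theorem for open manifolds (Theorem \ref{main}). Let $M^n$, $n\geq 5$, be uniformly simply connected. If $M$ is spin, it admits positive scalar curvature if and only if its fundamental class vanishes in $ko_n^{uf}(M)$. If $M$ is uniformly non-spin, the same holds with $H_n^{uf}(M;\Z)$. This decides the question for the universal cover of every closed manifold of dimension at least five, whatever its fundamental group. For these covers we also decide when there is a metric with $\kappa\geq0$. The vanishing of the class is necessary in all dimensions, with no connectivity assumption.

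Earlier obstructions on open manifolds are the averaged index of Roe \cite{Roe}, Whyte's class, and the index in the uniform Roe algebra (\cite{Sp}, \cite{En}). To get from the last of these to homology one needs an assembly map to be injective, and a counterexample to the coarse Novikov conjecture has been announced \cite{O4}. Recent preprints prove that positive scalar curvature bounds the codimension two Urysohn width (\cite{O2}, \cite{O3}), and, for closed manifolds, that it forces rational inessentiality \cite{O1} and the vanishing of the Dirac class in equivariant periodic $KO$-homology \cite{HA}. The last condition is also sufficient after multiplying by Bott manifolds. The results on closed manifolds concern periodic metrics. The width bound gives vanishing in locally finite homology, which forgets the bounds on coefficients that Whyte's obstruction measures.

We use no theorem from these preprints, but we owe two ideas to them. One is that $q$ functions can be flattened by stretching the metric, at a cost in scalar curvature proportional to $\log q$ \cite{O1}. Section 3 proves a version with the uniform bounds we need. The other is that the singular set of a minimal hypersurface can be hidden using the coordinates not yet cut \cite{O2}; see \cite{LUY} and \cite{BrW} for related arguments. In Section 4 we turn this into a deformation theorem for Dirac operators with potentials. That is what gives vanishing in connective rather than periodic $K$-theory, and it handles the non-spin case as well.

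\section{Infinite Surgery}

The metrics of \cite{BW2} come from pushing connected summands to infinity along a uniformly finite family of tails. The tails describe a bordism, and we begin by showing that any bordism will do.

A map, bundle or framing is \emph{uniform} if its derivatives in normal coordinates are bounded. For an embedding, a transverse intersection or a family of surgeries we also require a lower bound on the width of the tubular neighborhood, or on the angle. Boundaries have uniform collars. We use uniform triangulations and the resulting handle decompositions (see \cite{A}), and the chopping theorem of \cite{CG}.

We also use uniform versions of transversality, of general position, and of the theorem that surgery in codimension at least three preserves positive scalar curvature (\cite{GL}, \cite{SY1}). All three hold for the same reason. Each solves a problem on a compact set, and the solution survives a small change of the data. Data with uniformly bounded derivatives form a compact set, so the solutions can be chosen with uniform bounds. Overlapping problems are sorted into finitely many families of disjoint ones, and each family is treated by a perturbation too small to undo the previous ones.

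A manifold $A$ of bounded geometry is \emph{over $M$} if it has a control map $A\to M$, not necessarily continuous, such that unit balls have images of bounded diameter, and preimages of unit balls are covered by boundedly many unit balls. We regard $M$ as over itself by the identity.

A connected $M$ is \emph{uniformly simply connected} if for each $r$ there is an $R$ such that every loop in an $r$-ball contracts in the concentric $R$-ball. It is \emph{uniformly non-spin} if, for some $R$, every $R$-ball contains a $2$-sphere on which $w_2\neq0$. The universal cover of a closed manifold is uniformly simply connected, and is either spin or uniformly non-spin.

\begin{theorem}\label{bord}
Let $M^n$, $n\geq5$, be uniformly simply connected, and either spin or uniformly non-spin. Suppose there is a bordism over $M$, spin in the first case and oriented in the second, from $M$ to a manifold admitting positive scalar curvature. Then $M$ admits positive scalar curvature.
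\end{theorem}

\begin{proof}
Build the bordism from $M$ by attaching handles in order of index, and let $M_2$ be the level above the $2$-handles. It is obtained from the far end by surgeries of codimension at least three, so it admits positive scalar curvature. We undo the low handles by more such surgeries. By general position, a surgery on points or circles in a lower level can be moved off the attaching spheres of the $1$- and $2$-handles, and so can be performed in $M_2$.

Each $0$-handle creates a sphere. Join it by a $0$-surgery to a point of $M$ near its image under the control map. The result is again $M$, so we may assume there are no $0$-handles. The feet of each $1$-handle are now a bounded distance apart in $M$. Join them by a uniform family of disjoint arcs. These close up to circles running once over the handles. Surgery on the circles, framed to respect the spin structure if there is one, cancels the $1$-handles. Thus we may assume that $M_2$ comes from $M$ by surgery on a uniform family of circles, and is spin if $M$ is.

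Uniform simple connectivity gives spanning discs of bounded diameter. They can be chosen uniform, as triangulated balls of a given radius have finitely many combinatorial types. Since $n\geq5$ they can be made uniformly embedded and disjoint. Each closes up to a $2$-sphere in $M_2$ meeting the corresponding belt sphere once. Its normal bundle is trivial if $w_2$ vanishes on it. This is automatic in the spin case, and in the other case we arrange it by adding to the disc a nearby sphere with $w_2\neq 0$. Surgery on these spheres has codimension $n-2\geq3$ and returns $M$.
\end{proof}

\section{The uniformly finite fundamental class}

Let $E$ be a spectrum with spaces $E_j$. An $n$-cycle over $M$ is a stably framed manifold with boundary $A^{n+j}$ over $M$, with a uniformly continuous map from $A$ to a finite subcomplex of $E_j$ sending $\partial A$ to the base point. We identify cycles under uniformly continuous homotopy, under suspension (which replaces $A$ by $A\times I$), and under enlargement (extension by the base point over a larger manifold of the same dimension). Disjoint union makes the classes a group $E_n^{uf}(M)$. After suspension and isotopy, two enlargements $A'$, $A''$ of $A$ have the common enlargement
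$$A'\times[0,1]\ \cup\ A\times[1,2]\ \cup\ A''\times[2,3].$$
So a cycle represents zero exactly when an enlargement of some suspension is uniformly null homotopic.

From now on $(G,E)$ is $(Spin,ko)$ or $(SO,H\Z)$, and $MG\to E$ is the usual orientation. If $M$ has a $G$-structure, its stable normal disc bundle and Thom class form a cycle. We call its class $[M]_E$. It is also represented by the Pontryagin--Thom map of any uniform embedding of $M$ in a framed manifold over $M$.

Recall from \cite{BW1} that $H_n^{uf}(M;\Z)$ is the limit, over the Rips complexes of a net in $M$, of the homology of infinite chains with bounded integer coefficients.

\begin{lemma}
$[M]_{H\Z}=0$ if and only if the fundamental cycle of $M$ is zero in $H_n^{uf}(M;\Z)$.
\end{lemma}

\begin{proof}
Triangulate $A$ uniformly. A uniform map $A/\partial A\to K(\Z,j)$ is uniformly null homotopic exactly when its cocycle is the coboundary of a bounded cochain, because on each skeleton only finitely many different extension problems occur. By Poincar\'e duality with the dual cells, for a Pontryagin--Thom map this says that $M$ bounds a bounded chain in $A$. The control map carries such a chain to a Rips complex. Conversely, a finite coloring of its vertices immerses a Rips complex in a Euclidean space. The immersed regular neighborhood is a framed manifold over $M$, in which $M$ embeds uniformly when the dimension is large.
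\end{proof}

\begin{theorem}\label{main}
Let $M^n$ be a connected manifold of bounded geometry.
\begin{enumerate}
\item Suppose $M$ admits positive scalar curvature. If $M$ is oriented then $[M]_{H\Z}=0$, and if $M$ is spin then $[M]_{ko}=0$.
\item Suppose $n\geq5$ and $M$ is uniformly simply connected. If $M$ is spin and $[M]_{ko}=0$, or if $M$ is uniformly non-spin and $[M]_{H\Z}=0$, then $M$ admits positive scalar curvature.
\end{enumerate}
\end{theorem}

Both parts are proved by factoring through a finite complex. For the second we need the following description of the kernel of $MG\to E$.

\begin{theorem}\label{sj} (Stolz, Jung, F\"uhring; \cite{St2}, \cite{RS}, \cite{F})
For a finite complex $X$, each class in the kernel of $\Omega^G_*(X)\to E_*(X)$ is represented by a disjoint union of closed manifolds $\beta:B\to X$ of two kinds.
\begin{enumerate}
\item $B$ is a bundle whose fiber has positive scalar curvature and whose structure group acts isometrically, and $\beta$ is constant on fibers.
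\item There are closed manifolds $P_i$ of positive scalar curvature, a finite open cover $\{B_i\}$ of $B$, a subordinate partition of unity $\{\chi_i\}$, and a metric for which the sets $\bigcap_{i\in I}B_i$ are, compatibly, Riemannian products $C_I\times\prod_{i\in I}P_i$. On each of them $\beta$ and all the $\chi_l$ factor through $C_I$.
\end{enumerate}
\end{theorem}

This is usually quoted only as saying that $B$ has positive scalar curvature, so we recall where the structure comes from. In the spin case an odd multiple of the class is represented by an $\mathbb{HP}^2$-bundle \cite{St2}. In the oriented case the terms $H_*(X;\Omega_j^{SO})$, $j>0$, of the Atiyah--Hirzebruch spectral sequence are generated at $2$ by products $P\times C$ and twisted products $P\times_{\Z/2}\tilde C$. Here $P$ has positive scalar curvature. In the twisted case $\tilde C$ is an orientation cover, and $P$ is one of Wall's torsion generators, built from Dold manifolds, with an orientation reversing isometric involution. Finally, a power of $2$ times the class dies in a Baas--Sullivan theory with singularities $P_i$. The union of the singular faces of a null bordism, with corners rounded, is of the second kind, the $\chi_i$ being functions of the collar coordinates.

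\begin{proof}[Proof of Theorem \ref{main}(2)]
We have a Pontryagin--Thom map $A/\partial A\to MG_j$ for $M$ which is uniformly null homotopic in $E_j$. The null homotopy is a uniformly continuous map into the homotopy fiber of a map of finite complexes. Its image has compact closure by Arzel\`a--Ascoli, and the fiber has the homotopy type of a CW complex. So, up to uniform homotopy, our map is a composition
$$A/\partial A\stackrel{f}{\longrightarrow}T\stackrel{y}{\longrightarrow}MG_j,$$
with $T$ a finite complex and $y$ null homotopic in $E_j$.

Take $T$ to be a compact domain in a Euclidean space, with $f(A)$ away from $\partial T$, and let $O$ be a small open ball about the base point. Atiyah duality identifies the reduced cohomology of $T$ with the reduced homology of $X=(T\setminus O)/\partial T$, naturally in the spectrum. So $y$ is dual to a manifold $\beta:B\to X$ as in Theorem \ref{sj}, which we take smooth over the interior of $T$. Make $f$ uniformly transverse to $\beta$. By uniform transversality $M$ is $G$-bordant over $M$ to
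$$M'=\{(a,b)\in A\times B: f(a)=\beta(b)\}.$$

As $\beta$ is constant on the fibers of $B$, the manifold $M'$ with its induced metric has the same fibered structure, with uniform bounds. On pieces of the first kind, shrinking the fibers gives uniformly positive scalar curvature by O'Neill's formula. On pieces of the second kind, multiply the metric of $P_i$ by $e^{-t\chi_i}$. The warped product formula gives $\kappa\geq c\,e^{t\max_i\chi_i}-C(1+t^2)$, which is uniformly positive for large $t$. Now apply Theorem \ref{bord}.
\end{proof}

Part (1) rests on two theorems, proved in the next two sections. For a metric $g$ and a measure $m=e^\psi dvol_g$, Perelman's weighted scalar curvature is
$$\kappa(g,m)=\kappa_g-2\Delta\psi-|d\psi|^2,$$
where $\Delta=\dv\nabla$. Integration by parts gives, for compactly supported $\phi$,
\begin{equation}\label{form}
\int 4|d\phi|^2+\kappa_g\phi^2\ dvol_g\ \geq\ \int\kappa(g,m)\phi^2\ dvol_g .
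\end{equation}

\begin{theorem}\label{stretch}
There is an absolute constant $C$ with the following property. Let $(M^n,g_0)$ have bounded geometry and volume measure $m$, and let $f_1,\dots,f_q$, $q\geq3$, be bounded uniform functions with $|df_i|\leq\varepsilon$. For any $\delta,\eta>0$ there are a metric $g$ in the class of $g_0$ and uniform functions $u_i$ with
$$|u_i-f_i|\leq\delta,\qquad |du_i|_g\leq\eta,\qquad \kappa(g,m)\geq\kappa_{g_0}-Cn\varepsilon^2\delta^{-2}\log q .$$
\end{theorem}

The second theorem involves no uniformity. Let $B^d$ be any manifold without boundary. A \emph{triple} $(g,m,\Phi)$ on $B$ consists of a smooth metric, a smooth measure, and a $C^1$ map $\Phi:B\to S^k=\R^k\cup\{\infty\}$ whose support, the closure of $\{\Phi\neq\infty\}$, is compact. Only the germs of $g$ and $m$ along the support matter. The triple is \emph{empty} if $\Phi\equiv\infty$. Write $\|\cdot\|$ for the trace norm, the sum of the singular values. The \emph{margin} of a triple is the function
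$$\frac{\kappa(g,m)+|\Phi|^2-2\|d\Phi\|}{1+|\Phi|^2}.$$
It extends continuously over $\Phi^{-1}(\infty)$, since $2\|d\Phi\|/(1+|\Phi|^2)$ is the trace norm of $d\Phi$ in the round metric. The triple is \emph{positive} if its margin is.

A \emph{positive family} over a finite CW pair $(Y,Y')$ is a continuous family of positive triples, with supports in a common compact set, which is empty over $Y'$. If $B$ has a $G$-structure, we pull back the generator of $\tilde E^k(S^k)$ and integrate over $B$ to get its \emph{class} in $E^{k-d}(Y,Y')$.

\begin{theorem}\label{vanish}
The class of a positive family is zero.
\end{theorem}

We fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and vanishes exactly on $[2,\infty)$, and put $\zeta(x)=x/\chi(|x|)$. This is a map $\R^i\to S^i$ whose Lipschitz constant is independent of $i$.

We also need total spaces. Given a submersion to an open set in Euclidean space, with fiberwise metrics and measures, choose a horizontal distribution, give it $R^2$ times the Euclidean metric, and multiply the measures by Lebesgue measure. As $R\to\infty$, the weighted curvature of the total space and the trace norm of the derivative of any map converge on compact sets to their fiberwise values.

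\begin{proof}[Proof of Theorem \ref{main}(1)]
Rescale so that $\kappa\geq2$. Color a maximal $1$-separated set so that points of the same color are more than $10r$ apart. Volume grows at most exponentially, so $q\leq e^{Cr}$ colors suffice. Let $S_i$ be the color classes, and let $f_i$ be a uniform function within $1/100$ of $\min(1,d(\cdot,S_i)/r)$ with $|df_i|\leq2/r$. For $\delta=1/100$ the loss in Theorem \ref{stretch} is $O(1/r)$. We fix a large $r$ and obtain $g$ and $u:M\to\R^q$ with
$$\kappa(g,m)\geq1,\qquad |u_i-f_i|\leq1/100,\qquad\|du\|_g\leq\eta,$$
where $\eta$ is a small absolute constant. Distances in $M$ will still refer to the original metric.

Suppose $|u(x)-u(x')|<1/2$. If $x$ is within $1$ of $S_i$, then $x'$ is within $r-2$ of $S_i$. So $d(x,x')$ is less than $r$ or more than $9r$. Hence the preimage of the open $1/4$-ball about any $y\in\R^q$ falls into clusters of diameter at most $r$, separated by $9r$. The pairs ($y$, cluster) form a manifold $U'$ immersed in $\R^q$ in codimension zero. The map $u$ lifts to $\tilde u:M\to U'$, and the whole $1/4$-ball about $u(x)$ lifts with it. By chopping, choose $U\subset U'$ of bounded geometry between the $1/20$- and $1/10$-neighborhoods of $\tilde u(M)$. Picking a point in each cluster makes $U$ a framed manifold over $M$.

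Whitney's construction with a finite coloring of charts gives a uniform map $\iota$ from $M$ into the interior of a cube $I^p$, embedding each $2r$-ball uniformly. Then $(\tilde u,\iota)$ embeds $M$ uniformly in $U\times I^p$. Its Pontryagin--Thom map $\theta$ has values in a compact Thom space. Replace this space by a homotopy equivalent open set $\mathcal U$ in a Euclidean space, in which the zero section becomes a closed submanifold $\mathcal Z$ with a normal $G$-structure. Let $\mathcal U_0$ be a ball about the base point missing $\mathcal Z$. Extend $g$ and the density of $m$ uniformly to $U'\times I^p$.

Let $D$ be the closed $1/30$-ball in $\R^q$. For $v\in U$, restricting $\theta$, the metric and the density to $(v+D)\times I^p$ gives a vector valued function $\omega_v$ on $D\times I^p$. In the Banach space of such $C^4$ functions, let $\mathcal O$ be the open set where:
\begin{itemize}
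\item $\theta$ maps into $\mathcal U$, is transverse to $\mathcal Z$, and maps $D\times\partial I^p$ into $\mathcal U_0$;
\item the metric and density are positive, $\theta^{-1}(\mathcal Z)$ has weighted curvature greater than $1/2$, and its projection $w$ to $D$ has $\|dw\|<2\eta$.
\end{itemize}
The map $v\mapsto\omega_v$ is uniformly continuous, and its image has compact closure in $\mathcal O$. By a partition of unity it is uniformly close to a map into $\mathcal O_0$, the intersection of $\mathcal O$ with a finite dimensional space of smooth functions. Choose compact polyhedra $Y'\subset Y\subset\mathcal O_0$ containing the images of $\partial U$ and $U$, such that $\theta$ maps into $\mathcal U_0$ for all points of $Y'$.

Let $B$ be the set of $(\omega,w,t)\in\mathcal O_0\times\operatorname{int}D\times I^p$ with $\theta_\omega(w,t)\in\mathcal Z$. This is a $G$-manifold submersing to $\mathcal O_0$. For $y\in Y$ put
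$$\Phi_y(\omega,w,t)=\zeta\bigl(100w,\,K(\omega-y)\bigr).$$
For large $K$ the supports lie in a compact set and are empty over $Y'$. Give $B$ the total space metric with $R$ much larger still. On the supports the weighted curvature exceeds $1/3$, and the trace norm of $d\Phi_y$ in the round metric is $O(\eta)$. So the family is positive.

Its zero set is given by $\omega=y$ and $w=0$. The $p$-fold suspension of its class is therefore represented by the map $(y,t)\mapsto\theta_y(0,t)$ on $Y\times I^p$. By Theorem \ref{vanish} this map is stably null homotopic in $E$, relative to $Y'\times I^p\cup Y\times\partial I^p$. The null homotopy has compact domain, so it pulls back to a uniform null homotopy of the Pontryagin--Thom map of $M\subset U\times I^p$.
\end{proof}

\section{Stretching}

Let $a:\R\to(-1,1)$ be a smooth odd function with $a'>0$. Put $b=\sqrt{1-a^2}$, and assume that $pb(p)$ is nondecreasing. Given a function $u$, let $p=|du|$, $\nu=\nabla u/p$ and $X=a(p)\nu$. The field $X$ is smooth. Define $g'$ by
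$$g'^{-1}=g^{-1}-X\otimes X.$$
Then $g'\geq g$ and $|du|_{g'}=pb(p)$. For $a=p/\sqrt{1+p^2}$ this is the metric of the graph of $u$, and the next lemma is essentially the identity of \cite{SY2}. The general case is in \cite{O2} and \cite{O3}.

\begin{lemma}\label{identity}
Let $h=\dv_mX$. Where $du\neq0$,
$$\kappa(g',m)\geq\kappa(g,m)+h^2+2Xh+(\nu a)^2+|d\log b|^2_{g'} .$$
\end{lemma}

\begin{proof}
Write $g=p^{-2}du^2+g_u$ and $m=du\,m_u$. Let $II$ be the second fundamental form of the levels and $d^T$ the derivative along them. For a function $f$ put
$$Q(f)=2f\nu(\dv_m f\nu)+(\dv_mf\nu)^2+f^2|II|^2 .$$
The Gauss equation and the variation formula for mean curvature give
$$\kappa(g,m)=\kappa(g_u,m_u)-|d^T\log p|^2-Q(1).$$
For $g'$ the same formula holds with $pb$ in place of $p$ and $Q(b)$ in place of $Q(1)$. Expanding,
$$Q(f)=f^2Q(1)+2(\dv_m\nu)\,\nu(f^2)+\nu\nu(f^2)-(\nu f)^2 .$$
Since $a^2+b^2=1$, we get $Q(1)-Q(b)=Q(a)+(\nu a)^2+(\nu b)^2$, and $Q(a)\geq h^2+2Xh$. Finally $d\log b=-s\,d\log p$ with $0\leq s\leq1$, so
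$$|d^T\log p|^2-|d^T\log pb|^2\geq|d^T\log b|^2 .$$
Together with $(\nu b)^2$ this makes $|d\log b|_{g'}^2$.
\end{proof}

Nothing changes on the interior of $\{du=0\}$, so the consequences we draw from the lemma hold everywhere by continuity.

\begin{lemma}\label{pde}
Let $g$ have bounded geometry and let $\psi$ and $F$ be bounded uniform functions. Let $\beta$ be a smooth function of $p^2$, bounded below by a positive constant. Let $k:(-V,V)\to\R$, $V\leq\infty$, be an odd diffeomorphism with $k'$ bounded below by a positive constant. Then
$$\dv_mX=\beta\,k(u-F)$$
has a unique bounded uniform solution with $\sup|u-F|<V$. It depends smoothly on parameters.
\end{lemma}

\begin{proof}
Replace $F$ by $tF$ and use the continuity method, starting from $u=0$. The linearization is elliptic with zeroth order coefficient $-\beta k'$, so it is invertible on bounded H\"older spaces. In applying the maximum principle we may pass to a pointed limit, and so assume that extrema are attained. This gives uniqueness.

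At an extremum of $v=u-tF$, comparison with $tF$ bounds $k(v)$. So $v$ stays in a compact subinterval of $(-V,V)$. At a maximum of $p$ we have $\nabla_{\nabla u}\nabla u=0$. Differentiating the equation along $\nabla u$ and commuting derivatives then gives
$$\beta k'\,(p^2-t\langle dF,du\rangle)\leq(\nabla^2\psi-Ric)(X,\nabla u)\leq Cp .$$
Hence $p$ is bounded and the equation is uniformly elliptic. The De Giorgi--Nash and Schauder estimates bound all higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stretch}]
It is enough to treat $\eta=\varepsilon/2$, allowing any uniform measure $m$ and starting from $\kappa(g_0,m)$. For we can then repeat with $2^{-l}\varepsilon$ and $2^{-l/2}\delta/4$, $l=0,1,\dots$, and both the displacements and the losses form geometric series.

Put $F_i=f_i/\varepsilon$ and $V=\delta/\varepsilon$. Choose $a$ so that $pb(p)$ is increasing, strictly concave and less than $1/2$ for $p>0$, and equals $p/\sqrt{1+p^2/q^2}$ for $p\leq1/8$. Then $a(1/8)\leq1/q$. Let
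$$\gamma=1-\frac1{\log q},\qquad\beta=(a^2+q^{-2})^{\gamma/2},\qquad\omega=\frac\pi{2V},\qquad c=\frac{2\omega}{1-\gamma^2},$$
and $k(v)=c\tan\omega v$. Note that $a\leq\beta\leq e(a+1/q)$ and $0\leq a\,\partial_a\beta\leq\gamma\beta$.

For $i=1,\dots,q$ in turn, solve the equation of Lemma \ref{pde} for $F_i$ in the metric $g_{i-1}$, and let $g_i=g_{i-1}'$. The solution $u$ has $|du|_{g_i}\leq1/2$, and later steps only increase the metric, so we take $u_i=\varepsilon u$.

Let $\xi_i=|X|_{g_0}$. Then $XF_i\leq\xi_i\leq a$. Completing the square in $\nu a$ in Lemma \ref{identity} gives
$$\kappa(g_i,m)-\kappa(g_{i-1},m)\geq(1-\gamma^2)\beta^2k^2+2\beta k'\,(ap-\xi_i).$$
Now $k'=c\omega+\omega k^2/c$, and by the choice of $c$ the terms containing $k^2$ have non-negative sum. The loss is therefore at most $2c\omega\beta(\xi_i-ap)_+$. If $\xi_i>ap$, then either $p\leq1/8$ and $a\leq1/q$, or $a\leq8\xi_i$. In both cases the loss is at most
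$$CV^{-2}(\xi_i^2+q^{-2})\log q .$$
Finally, $\sum\xi_i^2$ is the trace of $g_0^{-1}-g_q^{-1}$ with respect to $g_0$, so it is at most $n$.
\end{proof}

\section{Index Theory}

We turn to Theorem \ref{vanish}. In periodic $K$-theory it is a Bochner argument for a Dirac operator with potential, of the kind used in \cite{Z}. For the connective statement we must first remove the family over the low dimensional cells of $Y$.

Call $\Phi$ \emph{tame} if its derivative vanishes on $\Phi^{-1}(\infty)$, so that $\|d\Phi\|=o(|\Phi|^2)$ as $|\Phi|\to\infty$. The map $\zeta$ is tame, and so is the smash product $(\Phi,\Psi)$ of tame maps. We use four elementary facts.

\medskip
(a) Strict lower bounds on the margin are open conditions. For fixed $g$ and $\Phi$ the margin is concave in $\psi$, so two measures satisfying a lower bound are joined by a path of such.

(b) A compact family can be made smooth and tame with arbitrarily small loss of margin. After smoothing, compose with a radial map of $S^k$ which is close to the identity, has Lipschitz constant close to $1$, and collapses a small disc about $\infty$.

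(c) Suppose $\Phi$ has margin at least $\sigma\in(0,1]$ at a point, and that there
$$|\Theta|\geq|\Phi|,\qquad\|d\Theta\|\leq\|d\Phi\|+\tfrac\sigma4(1+|\Theta|^2).$$
Then $\Theta$ has margin at least $\sigma/2$ at that point.

(d) If the margin is at least $\sigma\in(0,1]$, then by (\ref{form})
$$\int4|d\phi|^2+(\kappa_g+|\Phi|^2-2\|d\Phi\|)\phi^2\geq\sigma\int(1+|\Phi|^2)\phi^2$$
for all $\phi$ compactly supported in $\{\Phi\neq\infty\}$. Conversely, if $\Phi$ is tame and this holds, some measure has margin at least $\sigma/2$.

\medskip
To see the converse, let $P=\kappa_g+|\Phi|^2-2\|d\Phi\|-\frac\sigma2(1+|\Phi|^2)$. On a compact neighborhood of the support, $-4\Delta+\min(P,T)$ has positive first Dirichlet eigenvalue for large $T$. Otherwise the eigenfunctions have a non-zero weak limit $\phi$ in $H^1$ with $\int4|d\phi|^2+P\phi^2\leq0$, and $\chi(|\Phi|/L)\phi$ violates the inequality for large $L$. Lower the potential slightly to a smooth one, and take the square of the first eigenfunction as density on each component.

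\medskip
We \emph{stabilize} a tame triple by passing to $B\times\R^i$, with metric $g+R^2dz^2$ and map $(\Phi,\zeta(z))$. By (c) this preserves positivity for large $R$. It does not change the class of a family.

\begin{lemma}\label{dirac}
If $B$ is spin, the class of a positive family vanishes in $KO^{k-d}(Y,Y')$.
\end{lemma}

\begin{proof}
We may assume the family is tame and that $8$ divides $k$. We may also assume $B$ is closed, by doubling a neighborhood of the supports. Collapse $Y'$ to a point; it suffices to show that the unreduced class vanishes.

The Bott class is given by a graded real bundle on $S^k$ with a connection and an odd self-adjoint endomorphism $T$. We arrange that over the unit ball the connection is trivial and $T$ is Clifford multiplication by $x$, and that $T^2\geq1$ elsewhere. Pull these back by $\Phi/L$. By the index theorem for real families \cite{LM}, our class is the index of the twisted Clifford linear Dirac operators $D$, and hence of $D+\frac L2T$. The Lichnerowicz formula gives
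$$4(D+\tfrac L2T)^2\geq4\nabla^*\nabla+\kappa_g+P ,$$
where $P=|\Phi|^2-2\|d\Phi\|$ on $\{|\Phi|\leq L\}$. Elsewhere $\Phi/L$ has derivative $o(L)$ in the round metric, so $P=L^2-o(L^2)$. For large $L$ we get $\kappa(g,m)+P>0$ everywhere. By Kato's inequality and (\ref{form}), all the operators are invertible.
\end{proof}

\begin{proposition}\label{path}
For each $d$ there is a $c>0$ with the following property. If $\dim B=d\leq k$, then any triple $(g,m,\Phi)$ with margin at least $\sigma\in(0,1]$ is joined to an empty triple by a path of triples with margin at least $c\sigma$, whose metrics are at least $cg$ on their supports.
\end{proposition}

\begin{proof}
We use induction on $d$. If $d=0$ then $\Phi$ omits the value $0$, and we push it radially to $\infty$.

Let $d>0$. We take $\Phi$ smooth and tame, and write $\Phi=(\Phi_1,\Phi')$. Each deformation in Steps 1--4 will divide the margin by at most an absolute constant. Let $\tau$ be a sufficiently small absolute multiple of $\sigma$.

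\medskip\noindent\emph{Step 1: a path of graphs.}
Let $L$ be large; $o(\cdot)$ will refer to $L\to\infty$. Put $\chi_0=\chi(|\Phi|/L)$, and call $\{L\leq|\Phi|\leq2L\}$ the collar. As $|d\chi_0|=o(L)$, fact (c) lets us deform $\Phi$ to $\Phi/\chi_0$ through $\Phi/(1-s+s\chi_0)$.

By doubling, choose a closed manifold $\bar B$ with smooth data $g,m,\Phi$, where $\Phi$ is finite, agreeing with ours near $K=\{|\Phi|\leq4L\}$. Extend $\chi_0$ by zero off $K$. For $0\leq\vartheta<\pi/2$ define functions on $\bar B\times\R$ by
$$h=\tau z\cos\vartheta-\Phi_1\sin\vartheta,\qquad\hat\Phi_1=\tau z\sin\vartheta+\Phi_1\cos\vartheta,$$
and put $\hat\Phi=(\hat\Phi_1,\Phi')$. Take $a=p/\sqrt{1+p^2}$ and solve $\dv_mX=h(x,u)$ by Lemma \ref{pde}. For $\vartheta=0$ the solution is $u=0$. We identify $(\bar B,g')$ with the graph $\Gamma$ of $u$.

The unit normal to $\Gamma$ is $\mathbf n=(X,-b)$, and $X(h|_\Gamma)\geq\mathbf nh$ because $\partial_zh\geq0$. The map $(h,\hat\Phi)$ is a rotation of $(\tau z,\Phi)$. The trace norm of a matrix is at least that of its block diagonal part. So on $\Gamma$,
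$$h^2+|\hat\Phi|^2=\tau^2u^2+|\Phi|^2,\qquad|\mathbf nh|+\|d\hat\Phi\|_{g'}\leq\tau+\|d\Phi\|_g .$$
Put $\kappa_0=\kappa(g',m)-|d\log b|^2_{g'}$. Lemma \ref{identity} now gives, over $K$,
\begin{equation}\label{graph}
\kappa_0+|\hat\Phi|^2-2\|d\hat\Phi\|\geq\sigma(1+|\hat\Phi|^2)-2\tau .
\end{equation}

Next we show that $|h|\leq L/2$ on $\Gamma$ over the collar. Let $x$ be in the collar and let $r=8d/L$. On the $r$-ball about $x$ the map $\Phi$ varies by $o(L)$. Let $w=-\sqrt{r^2-d(x,\cdot)^2}$. Its slope at the boundary is infinite, so $u-w$ has an interior maximum $y$, and $u(x)\leq u(y)$. Comparison at $y$ gives $h(y,u(y))\leq2d/r=L/4$. Hence $h(x,u(x))\leq L/2$, and the lower bound is symmetric.

So over the collar $|\hat\Phi|\geq L/2$ and $\|d\hat\Phi\|=o(L^2)$. By (\ref{graph}) and (c), the triples $(g',m,\hat\Phi/\chi_0)$ form a path of the required kind on $B$ as $\vartheta$ varies. The estimates also allow us to add a small constant vector to $\Phi$ on $\bar B$, keeping $\chi_0$ fixed.

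\medskip\noindent\emph{Step 2: the limiting cylinder.}
Let $\vartheta_j\to\pi/2$. Adding a constant $e_j$ to $\Phi_1$ translates $u_j$ by $e_j\tan\vartheta_j/\tau$. By the pigeonhole principle we can choose $e_j\to0$ so that the volume of $\{|u_j|\leq R\}$ tends to zero for every $R$.

By the maximum principle $h$ is bounded on $\Gamma_j$, independently of $j$. Thus $\mathbf n$, extended by vertical translation, is a unit field of bounded divergence, and the $\Gamma_j$ are uniformly almost minimizing boundaries. We use the standard theory of these (\cite{Ma}; \cite{Ei}, Appendix A). A subsequence converges, locally in measure and in the Hausdorff sense, to a boundary which is regular off a closed set of Hausdorff codimension at least $7$ in it, and off that set the convergence is $C^{1,\alpha}$. Here it is smooth, by Schauder estimates, as the functions $h$ converge smoothly.

By the choice of $e_j$ the limit is a cylinder $\Sigma\times\R$, possibly empty. Its singular set is $Z\times\R$, with $Z$ compact of dimension at most $d-8$. As $k\geq d$, the set $\Phi'(Z)$ has measure zero. After adding a small constant to $\Phi'$, which does not affect $u_j$, we may assume that $|\Phi'|\geq\mu>0$ on a neighborhood $O$ of $Z$.

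\medskip\noindent\emph{Step 3: restricting the height.}
For large $j$ we have $|d\hat\Phi_1|\leq2\tau$. The functions $\zeta_s(t)=t/(1-s+s\chi(|t|))$ satisfy $|\zeta_s'|\leq C(1+\zeta_s^2)$ with $C$ absolute. So by (c) we may deform $\hat\Phi/\chi_0$ through $(\zeta_s(\hat\Phi_1),\Phi')/\chi_0$, $0\leq s\leq 1$.

The support now lies in $|z|\leq3/\tau$. There $h$ tends to $-\Phi_1$, so over the collar $|\Phi'|\geq L/2$. Using (c) again, we deform the denominator of the first component linearly from $\chi_0$ to $1$, and arrive at
$$(\zeta(\hat\Phi_1),\ \Phi'/\chi_0).$$
In these uses of (c) the comparison is with $\hat\Phi$. By (\ref{graph}), the bounds on the margin hold even with $\kappa_0$ in place of $\kappa(g',m)$.

\medskip\noindent\emph{Step 4: hiding the singular set.}
Suppose $Z\neq\emptyset$, so that $d\geq8$. The constants in this step are independent of $j$. Embed $\bar B$ isometrically in a Euclidean space. Cover $Z$ by finitely many balls $B(x_i,r_i)$, centered on $Z$, with $\sum r_i^{d-15/2}$ very small. Let $l=d-7/2$ and
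$$\rho_i=(|x-x_i|^2+r_i^2)^{1/2},\qquad J=1+\sum r_i^{\,l-4}\rho_i^{-l}.$$
Let $\mathcal L=\Delta_{g'}+\langle d\psi,d\,\cdot\,\rangle_{g'}$, where $m=e^\psi dvol_g=be^\psi dvol_{g'}$. The graphs have bounded mean curvature, so $\mathcal L(\rho_i^2/2)\geq d-1-C\rho_i$. Therefore
$$\mathcal L\rho_i^{-l}\leq-l\rho_i^{-l-2}(\tfrac12-C\rho_i).$$
For any $A$, it follows that $\mathcal L\rho_i^{-l}+A\rho_i^{-l}\leq C(A)$. So given $A$ and $\eta>0$ we can choose the cover so that $\mathcal LJ\leq\eta-A(J-1)$ and $\{J\geq2\}\subset O$. Then
\begin{align*}
\kappa(g',\sqrt J\,m)&=\kappa(g',m)-\mathcal LJ/J-\langle d\log b,d\log J\rangle+\tfrac34|d\log J|^2\\
&\geq\kappa_0+A(1-1/J)+\tfrac12|d\log J|^2-\eta .
\end{align*}
Taking $\eta$ small, we may deform the measure to $\sqrt J\,m$ by (a).

Let $\lambda$ be a smooth function of $J$ which is $1$ for $J\leq2$ and satisfies $0\leq d\log\lambda/d\log J\leq1/3$, with the value $1/3$ for $J\geq3$. On $B(x_i,2r_i)$ we have $\lambda\geq c\,r_i^{-4/3}$. Smooth the minimum of the usual cutoffs of these balls. This gives a function $\chi_1$, zero near $Z$ and $1$ off the doubled balls, with $|d\chi_1|/\lambda\leq C\max r_i^{1/3}$. Put
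$$\Lambda=\frac\lambda{\chi_0\chi_1},\qquad\Psi=\Lambda\Phi'.$$
Where $J\leq2$ this is still $\Phi'/\chi_0$. On the part of the support where $J\geq2$,
\begin{align*}
2\|d\Psi\|&\leq C\Lambda+\tfrac23|\Psi||d\log J|+2|\Psi|^2\frac{|d(\chi_0\chi_1)|}{\lambda|\Phi'|}\\
&\leq C(\mu)+\tfrac12|d\log J|^2+\tfrac12|\Psi|^2 .
\end{align*}
Here we used $|\Psi|\geq\mu\Lambda$, and the smallness of $|d\chi_0|/|\Phi'|$ and $|d\chi_1|/\lambda$. By (\ref{graph}), $\kappa_0$ is bounded below on the support. So if $A$ was chosen large, $(\zeta(\hat\Phi_1),\Psi)$ has margin at least $1/2$ where $J\geq2$. The same estimate holds as we turn on first $\lambda$, through $\lambda^s$, and then $\chi_1$, through $1-s+s\chi_1$.

\medskip\noindent\emph{Step 5: induction.}
We have reached a triple on $\Gamma_j$ with map $(\zeta(\hat\Phi_1),\Psi)$, where $\Psi=\Phi'/\chi_0$ if $Z$ is empty. Its support lies in a fixed compact set missing $Z\times\R$. Let $\Sigma_0$ be a small neighborhood of the support of $\Psi$ in $\Sigma\setminus Z$. For large $j$ we identify $\Sigma_0\times(-4/\tau,4/\tau)$ with a neighborhood of the support in $\Gamma_j$. The metrics converge smoothly to the product metric, and the maps converge in $C^1$ to $(\zeta(\tau z),\Psi)$.

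The inequality in (d) passes to the limit. Apply it to $\phi(x)\chi(2\sqrt\tau|z|)$. The terms from the $z$ variable are $O(\tau)$, so $\Psi$ satisfies that inequality on $\Sigma_0$ with a fixed multiple of $\sigma$. By (d) we get a measure on $\Sigma_0$ for which $\Psi$ has such a margin, and by (c) so does the product triple. By (a), for large $j$ our triple is joined to the product triple.

Now replace $dz^2$ by $R^2dz^2$ with $R$ increasing. By induction and (b), $\Psi$ is joined to the empty triple on $\Sigma_0$ by a tame path. For large $R$ the stabilization of this path finishes the deformation. The metrics in Steps 1--4 were at least $g$, so the lower bound on the metrics also follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $j=k-d$. We claim that after stabilization and homotopy the family is empty over $Y''=Y'\cup Y^{(j)}$.

Working one cell at a time, suppose it is empty over a subcomplex containing the boundary of an $i$-cell, $i\leq j$. We may assume that over the open cell it is a smooth tame family $\mathbf a_y$, $y\in\R^i$, which is empty for large $|y|$. Its total space is a triple on $B\times\R^i$ whose margin is bounded below independently of the large parameter $R$. As $d+i\leq k$, Proposition \ref{path} gives a path $\mathbf b_s$ from this triple to the empty one, which we make tame. Along the path the margin is bounded below and $\|dz\|\leq C/R$, with constants independent of $R$.

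Consider the total space of $z\mapsto\mathbf a_{y+tz}$, with the extra component $\zeta(z)$. For $t=0$ this is the stabilization of $\mathbf a_y$. For $t=1$ it is $\mathbf b_0$, translated by $-y$, with the extra component $\zeta(z)$. Now replace $\mathbf b_0$ by $\mathbf b_s$. For large $R$ all these triples are positive by (c), and they are empty for large $|y|$. So the stabilized family is null homotopic on the cell, relative to its boundary. Homotopy extension proves the claim.

The class therefore comes from the class of a positive family over $(Y,Y'')$. This pair has cells only in dimensions above $j$. Hence $H^j(Y,Y'';\Z)=0$, and $ko^j(Y,Y'')\to KO^j(Y,Y'')$ is an isomorphism. Lemma \ref{dirac} finishes the spin case.
\end{proof}

Theorem \ref{main} is now proved.

\section{Applications}

For universal covers the connectivity hypotheses are automatic.

\begin{corollary}\label{covers}
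Let $M$ be the universal cover of a closed manifold of dimension $n\geq5$. Then $M$ admits positive scalar curvature if and only if its fundamental class vanishes, in $ko_n^{uf}(M)$ if $M$ is spin and in $H_n^{uf}(M;\Z)$ if it is not.
\end{corollary}

In the non-spin case the answer depends only on the homotopy type of the closed manifold. It is also unchanged if we allow every bounded geometry metric which is merely bi-Lipschitz to a periodic one.

The theorem applies as well to the infinite connected sums $M\#_SN$ of \cite{BW2} and \cite{W}, with $M$ uniformly simply connected of dimension $n\geq5$, $N$ closed and simply connected, and no assumption on the curvature of $M$. The sum is bordant over $M$ to $M\sqcup(S\times N)$. If both $M$ and $N$ are spin, it admits positive scalar curvature exactly when $[M]_{ko}+[S\times N]_{ko}=0$. If $N$ is not spin and $S$ is coarsely dense, it does so exactly when $[M]=0$ in $H_n^{uf}(M;\Z)$.

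Whyte's obstruction also rules out $\kappa\geq0$. Ours cannot, as Euclidean space shows. Among universal covers the exceptions can be listed.

\begin{theorem}
Let $M$ be the universal cover of a closed manifold of dimension at least five. Then $M$ has a metric with $\kappa\geq0$ in its bounded distortion class if and only if the class of Corollary \ref{covers} vanishes, or $M$ is bounded distortion diffeomorphic to $\R^k\times F$ with $F$ closed and Ricci flat.
\end{theorem}

\begin{proof}
Both conditions are sufficient. Suppose $\kappa_g\geq0$ and the class is non-zero. Run the Ricci flow for a short time $T$. By Shi's estimates it stays in the bounded distortion class, and it preserves $\kappa\geq0$. By Theorem \ref{main} there are points $x_i$ with $\kappa(x_i,T)\to0$. Move them into a compact set by deck transformations and pass to a limit of the translated flows. The strong maximum principle for $\partial_t\kappa=\Delta\kappa+2|Ric|^2$ shows that the limit is a Ricci flat metric in our class.

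Write it as $\R^k\times F$. If $F$ is not compact, take a limit in the same way, based at the midpoints of longer and longer minimizing segments in $F$. By the Cheeger--Gromoll splitting theorem the new limit has a larger Euclidean factor. After finitely many steps $F$ is compact.
\end{proof}

The cover can admit positive scalar curvature when the closed manifold does not \cite{BW2}. In the following situation this cannot happen, and any metric of positive scalar curvature on the cover can be traded for a periodic one.

\begin{corollary}
Let $X^n$, $n\geq5$, be closed and oriented, with non-spin universal cover $M$. Suppose $\pi=\pi_1(X)$ is amenable and $H_n(\pi;\Z)$ is torsion free. Then $M$ admits positive scalar curvature if and only if $X$ does.
\end{corollary}

\begin{proof}
We have $H_n^{uf}(M;\R)=H_n(\pi;\ell^\infty\pi)$, and an invariant mean splits the map to this group from $H_n(\pi;\R)$. So if $[M]=0$, the image of $[X]$ in $H_n(\pi;\Z)$ is torsion, and hence zero. Then $X$ has positive scalar curvature by the theorem of Stolz and Jung (\cite{RS}, \cite{F}). The converse is clear.
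\end{proof}

For $\pi=\Z^k$ with $k>n$, the locally finite class of $M$ lies in $H_n^{lf}(\R^k)=0$, while the uniformly finite class is non-zero whenever the image of $[X]$ is. As in \cite{W}, the whole obstruction lies in the bound on the coefficients.

Theorem \ref{main}(2) leaves open the case of dimension four, and that of manifolds which are non-spin but contain arbitrarily large spin balls. We also do not know whether part (1) holds for all complete metrics bi-Lipschitz to the given one, since bounded geometry of the positive metric is what lets us factor through a finite complex.

\end{document}
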